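\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\bG}{\mathbf G}
\newcommand{\bA}{\mathbb A}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fo}{\mathfrak o}
\newcommand{\sfO}{\mathsf O}
\newcommand{\sfP}{\mathsf P}
\newcommand{\sfQ}{\mathsf Q}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
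\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\title[Length saturation on compact arithmetic manifolds]{Length saturation for geodesics avoiding a hole in a compact arithmetic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a closed congruence locally symmetric manifold of rank one, of any dimension and type. We prove that the closed geodesics avoiding a given small subset of $M$ realize almost every length of $M$, and almost every locally admissible characteristic polynomial, with a power saving in the number of exceptions. In particular, a density one local-global principle of the kind conjectured by Kontorovich and Zhang holds for the groups obtained by cutting a closed congruence hyperbolic manifold along a nonseparating totally geodesic hypersurface of small relative area. These groups have infinite covolume and contain no parabolic elements.
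\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Background and motivation}
The manifolds in the title are the quotients
\[M=\Ga\backslash X,\qquad \Ga=\bG(\bQ)\cap K,\]
where
\begin{itemize}
\item $\bG$ is a simply connected, almost $\bQ$-simple, anisotropic group over $\bQ$, and $G=\bG(\bR)$ has real rank one;
\item $X$ is the symmetric space of $G$, so it is a real, complex or quaternionic hyperbolic space or the Cayley plane;
\item $K\subset\bG(\bA_f)$ is a compact open subgroup such that $\Ga$ is torsion free.
\end{itemize}
Every closed arithmetic manifold of rank one is commensurable to one of these.

Let $h$ be the entropy of the geodesic flow. There are about $e^{hL}$ closed geodesics of length at most $L$. The length of a geodesic is determined by its characteristic polynomial, and integrality leaves room for only $O(e^{hL/2})$ polynomials. A family of geodesics can therefore be exponentially sparse and still be large enough to realize all lengths. The problem is whether natural families of this kind do so.

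For the geodesics confined to a compact part of the modular surface, this is the local-global conjecture for traces of Bourgain and Kontorovich \cite{BK18}, which grew out of questions of McMullen \cite{McM09}. Kontorovich and Zhang \cite{KZ} formulated a density one version, the \emph{asymptotic length-saturation conjecture}, for hyperbolic manifolds whose fundamental group is contained in an arithmetic group. They proved it for Zariski dense covers of the modular surface with a cusp, and their proof uses the parabolic elements. Without parabolic elements, the circle method of \cite{BK14} gives density one for matrix entries. For traces, \cite{BK17,BK18,McK} give levels of distribution and sieve results. All these works concern nonuniform lattices in $\mathrm{SL}_2$. For a closed arithmetic manifold, we know of no earlier result in which the geodesics missing an open set are shown to realize even a positive proportion of the lengths.

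There are two difficulties in this setting.
\begin{itemize}
\item The lattice has no unipotent elements and no continued fraction coding.
\item In higher dimension the trace is replaced by a point of the Steinberg base. Such a point may correspond to several rational conjugacy classes, which can meet $\Ga$ very unevenly.
\end{itemize}

\subsection{Main results}
Let $\chi:\bG\to\fC=\bG/\!/\bG$ be the adjoint quotient. We call $\chi(\ga)$ the \emph{characteristic polynomial} of $\ga$. For quaternion algebras it is the trace. A point $\sigma\in\fC(\bQ)$ is \emph{admissible} if it lies in $\chi(K)$ and is the image of a loxodromic element of $G$. The translation length of that element depends only on $\sigma$, and we denote it by $\ell(\sigma)$.

Let $E\subset T^1M$ be closed, let $E_r$ be its $r$-neighbourhood, and let $\mu$ be the Liouville probability measure. We say that $E$ is \emph{$c$-small} if
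\begin{equation}\label{small-eq}
\mu(E_r)\le \frac{c\,r}{\log(2/r)}\qquad\text{for some }0<r\le1 .
\end{equation}

\begin{thm*}
There is $c>0$, depending only on $\bG$, such that for every $M$ as above and every $c$-small $E$ there is $\eta>0$ with the following properties as $L\to\infty$.
\begin{enumerate}
\item There are $\asymp e^{hL/2}$ admissible $\sigma$ with $\ell(\sigma)\le L$. All but $O(e^{(h/2-\eta)L})$ of them are characteristic polynomials of closed geodesics disjoint from $E$.
\item The closed geodesics of $M$ have $\asymp e^{hL/2}$ distinct lengths up to $L$. All but $O(e^{(h/2-\eta)L})$ of them are lengths of closed geodesics disjoint from $E$.
\end{enumerate}
\end{thm*}

See Theorem~\ref{main-thm}, which also gives an asymptotic formula for a weighted count of these geodesics. Condition \eqref{small-eq} holds for the vectors based in a thin tube around any compact submanifold of codimension at least two. Examples are a small disc in a surface and a thin tube around a link in a $3$-manifold. Because $c$ does not depend on $K$, the theorem also applies to hypersurfaces.

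\begin{cor*}
Suppose that $X$ is a real hyperbolic space. There is $c'>0$, depending only on $\bG$, with the following property. Let $\Sigma\subset M$ be a closed, embedded, two-sided totally geodesic hypersurface with connected complement and with $\mathrm{area}(\Sigma)\le c'\vol(M)$. Then the infinite index subgroup $\Lambda=\pi_1(M-\Sigma)$ of $\Ga$ realizes all but $O(e^{(h/2-\eta)L})$ of the admissible $\sigma$ with $\ell(\sigma)\le L$, for some $\eta>0$. The same holds for the lengths of $M$.
\end{cor*}

The hypothesis can be met on every surface $M$ of large genus attached to $\bG$, since there is a nonseparating simple closed geodesic of length $O(\log\vol M)$ \cite{BS94}. In higher dimension it is met by lifts of the hypersurfaces of Millson \cite{Mi76} to deep congruence covers. Twisting a surface $M$ along $\Sigma$ does not change the lengths of $\Lambda$. So there are uncountably many nonarithmetic closed surfaces whose length set contains almost every length of $M$.

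The proof starts from an arbitrary closed geodesic and conjugates it by Hecke correspondences. This preserves the characteristic polynomial. We show that the conjugates at two different primes avoid $E$ almost independently, and a second moment over primes then produces a conjugate that avoids $E$. Hecke equidistribution gives the independence for geodesic segments. The main analytic step transfers it to closed geodesics, on covers of exponentially large degree.

Conjugating at split primes goes back to Linnik \cite{Lin68}; see also \cite{ELMV}. The transfer is a one-dimensional polymer expansion of the kind used in statistical mechanics. To pass from geodesics to lengths we use the mass formula on the Steinberg base, in the normalization of Frenkel, Langlands and Ng\^o \cite{FLN}. We combine it with the obstruction theory of Langlands and Kottwitz \cite{Kot86}, and with generic tori as in Prasad and Rapinchuk \cite{PR09}.

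\begin{rem*}
We do not prove that every large admissible $\sigma$ occurs. Nor do we treat cusped manifolds, or arbitrary subgroups of large critical exponent. Thus the conjectures of \cite{BK18} and \cite{KZ} are not settled here in their full generality. The implied constants are ineffective, because we use the Brauer--Siegel theorem.
\end{rem*}

\subsection{Organization of the article}
In \S\ref{recall-section} we collect the facts that we need on the Steinberg base and on Hecke correspondences. In \S\ref{chain-section} we compare closed geodesics with segments. The second moment is computed in \S\ref{average-section}. In \S\ref{arith-section} we count admissible points, bound their multiplicities from below, and prove the main results.

\subsection{Notations and conventions}
\subsubsection{Group theoretic notations}
Let $d$ be the absolute rank of $\bG$, $W$ its absolute Weyl group and $Z$ its center. Let $\sfQ\subset\sfP$ be the root and weight lattices, $\alpha_i$ the simple roots and $\varpi_i$ the fundamental weights. By strong approximation, $\bG(\bQ)$ is dense in $\bG(\bA_f)$. We put $Y=\Ga\backslash G$. A \emph{congruence cover} of $Y$ is a space $Y'=\Ga'\backslash G$ with $\Ga'\subset\Ga$ a congruence subgroup, and its degree is $\deg Y'=[\Ga:\Ga']$.

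\subsubsection{Geometric notations}
The maximal sectional curvature of $X$ is $-1$, and unit tangent bundles carry the Sasaki metric. We write $T^1X=G/M_0$ with $M_0$ compact. The geodesic flow is right translation by $a_t=\exp(tH)$, and we choose the positive roots so that $H$ is dominant. Then
\[h=\sum_{\alpha>0}\alpha(H)=2\sum_i\varpi_i(H).\]

Closed geodesics are oriented and need not be primitive, so they correspond to the nontrivial conjugacy classes of $\Ga$. Such an element $\ga$ is conjugate in $G$ to an element of $a_{\ell(\ga)}M_0$. Its centralizer $\Ga_\ga$ is infinite cyclic, and $\ell_0(\ga)$ denotes the length of a generator.

The letter $C$ denotes constants that depend only on $\bG$. Unless we say otherwise, implied constants may also depend on $K$, $E$, $r$ and on fixed small parameters.

\section{Recollection on the Steinberg base and Hecke correspondences}\label{recall-section}

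\subsection{The Steinberg base}\label{base-subsection}
The facts recalled here are due to Steinberg \cite{St65}.

\subsubsection{}
The fundamental characters $\chi_1,\dots,\chi_d$ are coordinates on $\fC_{\bar\bQ}$, and the Galois group permutes them. Hence $\fC$ is the affine space underlying an \'etale $\bQ$-algebra $F$ of degree $d$. We put $\fC(\bZ)=\cO_F$. Elements of compact $p$-adic groups have integral eigenvalues, so admissible points lie in $\fC(\bZ)$.

In any characteristic, each geometric fiber of $\chi$ contains exactly one conjugacy class whose centralizers have dimension $d$. This is the \emph{regular} class, and $\chi$ is smooth along it.

\subsubsection{Discriminant}
The function $D=\prod_\alpha(1-\alpha)$, the product being over all roots, is a polynomial on $\fC$ with integer values on $\fC(\bZ)$. On a maximal torus put $\omega^{\rm can}=\bigwedge_i d\varpi_i/\varpi_i$. A constant volume form $\omega_\fC$ on $\fC$ pulls back to a constant multiple of $D^{1/2}\omega^{\rm can}$.

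If $\sigma\in\fC(\bQ)$ and $D(\sigma)\ne0$, then $X_\sigma=\chi^{-1}(\sigma)$ is a single geometric conjugacy class, whose centralizers are maximal tori. These descend to a torus $T_\sigma$ over $\bQ$ with character lattice $\sfP$. Over a field that splits $\bG$, the Galois group acts on this lattice through $W$.

\subsubsection{}
We fix a finite set of primes $S$, containing those that divide $|Z|$ or ramify in $F$. We choose it so large that $\bG$ extends to a semisimple group over $\bZ[1/S]$, that the objects above and a gauge form $\omega_\bG$ spread out over this ring, and that $K=K_S\times\prod_{p\notin S}K_p$ with $K_p=\bG(\bZ_p)$.

\subsection{Spectral gap}
Write $\bG=\mathrm{Res}_{F_0/\bQ}\bG_0$ with $\bG_0$ absolutely almost simple. We use the following form of property $(\tau)$, whose proof was completed by Clozel \cite{Cl03}; see \cite[\S4]{EMMV}.

\begin{thm}\label{tau-thm}
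There is an integer $b$ such that, at every place $v$ where $\bG_0$ is isotropic, the $b$-th tensor power of $L^2_0(\bG(\bQ)\backslash\bG(\bA))$ is a tempered representation of $\bG_0(F_{0,v})$.
\end{thm}

By \cite{CHH}, matrix coefficients are then controlled by the $b$-th root of the Harish-Chandra function. In particular, let $\Psi$ be convolution by a fixed function in $C_c^\infty(G)$. Then, uniformly over all congruence covers $Y'$,
\begin{equation}\label{mixing-eq}
\|\Psi\,a_R\,\Psi\|_{L^2_0(Y')}\to0\qquad(R\to\infty).
\end{equation}

\subsection{Hecke correspondences}\label{hecke-subsection}
\subsubsection{}
Let $p\notin S$ be a large prime at which $\bG$ splits. Let $\tilde\alpha$ be the highest root of one simple factor, and put
\[\tau_p=\tilde\alpha^\vee(p),\qquad\cX_p=K_p\tau_pK_p/K_p .\]
Then $|\cX_p|\le p^C$. Choose $\delta_p\in\bG(\bQ)\cap\tau_pK$ and put $Y_p=(\Ga\cap\delta_p\Ga\delta_p^{-1})\backslash G$. This is the cover of $Y$ attached to the transitive $\Ga$-set $\cX_p$. There is a second covering map
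\[\pi_p:Y_p\to Y,\qquad x\mapsto\delta_p^{-1}x .\]
It is attached to $K_p\tau_p^{-1}K_p/K_p$. This set equals $\cX_p$, because $-\tilde\alpha^\vee\in W\tilde\alpha^\vee$. So the two covers are isomorphic.

For $p\ne q$, strong approximation shows that $Y_{pq}=Y_p\times_YY_q$ is connected. Hence it is a congruence cover. The Harish-Chandra function is at most $C/p$ at $\tau_p$. By Theorem~\ref{tau-thm}, the normalized Hecke operator therefore has norm at most $Cp^{-1/b}$ on $L^2_0(Y)$, as in \cite{COU}. Thus for real $\phi\in L^2(Y)$, and with probability measures throughout,
\begin{equation}\label{hecke-eq}
\Big|\int_{Y_{pq}}\phi(\pi_px)\,\phi(\pi_qx)\,dx-\Big(\int_Y\phi\Big)^2\Big|\le C(pq)^{-1/b}\|\phi\|_2^2 .
\end{equation}

\begin{lem}\label{components-lem}
The space $Y_p\times_YY_p$ is a union of at most $|W|+3$ congruence covers.
\end{lem}
\begin{proof}
We count the $K_p$-orbits on $\cX_p\times\cX_p$. We have $\langle\alpha,\tilde\alpha^\vee\rangle\le1$ for every root $\alpha\ne\tilde\alpha$. So the stabilizer of $\tau_pK_p$ contains the second congruence subgroup. Its image in $\bG(\bF_p)$ is the parabolic subgroup fixing the line $l_0=\fg_{-\tilde\alpha}$. Its intersection with the first congruence subgroup gives the hyperplane $l_0^\perp$ of $\fg=\mathrm{Lie}(\bG)(\bF_p)$, the orthogonal being taken for the Killing form.

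Thus $\cX_p$ maps onto the set of conjugates $l$ of $l_0$, and the fiber over $l$ is a torsor under $\fg/l^\perp$. The pairs $(l,l')$ form at most $|W|$ orbits. If $l\ne l'$, then $\fg$ is transitive on the product of the two fibers. If $l=l'=l_0$, a pair is determined up to $\fg$ by its difference in $\fg/l_0^\perp\cong\bF_p$. The group $\tilde\alpha^\vee(\bF_p^\times)$ multiplies this difference by arbitrary nonzero squares, which leaves at most three orbits.
\end{proof}

\section{Chains and their weights}\label{chain-section}

\subsection{Weights of segments}
Fix $E$ and $r$. On $T^1M$ define
\[V(v)=\max\Big(\frac{r}{\mathrm{dist}(v,E)^2}-\frac4r,\ 0\Big)\in[0,\infty].\]
The \emph{weight} of an orbit segment or closed geodesic $J$ is $w(J)=\exp(-\int_JV)$. It is $0$ if $J$ meets $E$, and $1$ if $J$ misses $E_{r/2}$. Let $s(t)$ be the mean weight of a segment of length $t$ with $\mu$-random initial vector. This function is nonincreasing. We define the \emph{escape rate}
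\[\kappa=-\limsup_{t\to\infty}t^{-1}\log s(t).\]

Two segments are \emph{$\delta$-close} if their lengths differ by at most $\delta$ and they stay within distance $\delta$ at equal times.

\begin{lem}\label{holder-lem}
Let $R\ge3$. If $J,J'$ are $\delta$-close and have lengths in $[R-1,R+1]$, then $|w(J)-w(J')|\le CRr^{-1}\delta^{1/4}$.
\end{lem}
\begin{proof}
We may assume $\delta\le1$. Let $y$ be the distance from $J$ to $E$. If $0<y\le r/2$, then $J$ stays within $2y$ of $E$ for a time at least $y$, so $\int_JV\ge r/(4y)-2$. Hence $w(J)\le Cy/r$ for all $y$. The distance from $J'$ to $E$ differs from $y$ by at most $2\delta$. This proves the lemma when $y\le4\delta^{1/4}$.

Otherwise both segments stay at distance at least $2\delta^{1/4}$ from $E$. There $V$ is bounded by $\delta^{-1/2}$, and it is a $\delta^{-3/4}$-Lipschitz function of the distance to $E$. So the two integrals differ by at most $(R+2)\delta^{1/4}$.
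\end{proof}

\subsection{Chains}
\subsubsection{Shadowing}
Fix a small compact neighbourhood $U$ of $M_0$ in $G$. Fix a smooth probability density $\psi$ that is supported in $U$ and positive on $M_0$. These choices depend only on $\bG$. For $R$ large put
\[f=\psi*\delta_{a_R}*\psi .\]

A \emph{chain} in $G$, or in a quotient $\Ga'\backslash G$, is a sequence of points $(x_j)_{j\in\bZ}$ together with steps $g_j\in Ua_RU$ such that $x_{j+1}=x_jg_j$. We call $(x_j,g_j)$ the \emph{edge} $j$.

A chain in $G$ is a pseudo-orbit of the geodesic flow with small jumps. By the shadowing lemma, there is a unique geodesic passing in order within distance $1/4$ of the images of all the $x_j$ in $X$. We cut it at the nearest points to these images and get consecutive segments $J_j$. Their lengths $t_j$ lie in $[R-1,R+1]$. The construction commutes with left translation, so it descends to quotients.

In curvature at most $-1$, two geodesic segments with nearby endpoints are exponentially close away from the ends. Consequently, for $k\ge1$,
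\begin{equation}\label{local-eq}
\begin{gathered}
\text{if two chains share the edges }j-k,\dots,j+k,\\
\text{then their segments }J_j\text{ are }Ce^{-k(R-1)}\text{-close.}
\end{gathered}
\end{equation}

\subsubsection{Random chains}
Let $Y'$ be a congruence cover. In a \emph{random chain}, $x_0$ is uniform in $Y'$ and the steps are independent with density $f$. This is a stationary Markov chain, and we denote expectation by $\bE$. The $t_j$ depend only on the steps. Given the steps, the initial vector of each $J_j$ is uniformly distributed.

The transition operator $\cT$ is convolution by $f$. We write $\cT=\Pi+\cT_0$, where $\Pi$ is the projection onto the constants. Convolution by $\psi$ has squared Hilbert--Schmidt norm $O(\deg Y')$. So the trace norms satisfy
\begin{equation}\label{tracenorm-eq}
\|\cT_0\|_1\le\|\cT\|_1\ll\deg Y' .
\end{equation}
To a bounded function $\phi$ of the edges $i,\dots,i'$ we attach the operator
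\[\sfO(\phi)u(x)=\bE\big[\phi\,u(x_{i'+1})\mid x_i=x\big].\]
Its norm is at most $\|\phi\|_\infty$. If $|\phi|\le\phi'$, then $\|\sfO(\phi)\|\le\|\sfO(\phi')\|$.

\subsubsection{Closed chains}
A \emph{closed chain} is a chain of period $m$. A lift to $G$ satisfies $\tilde x_m=\ga\tilde x_0$ for some $\ga\in\Ga'$, called its \emph{holonomy}. The segments $J_1,\dots,J_m$ make up the closed geodesic of $\ga$. We give the closed chains the measure $\nu$ defined by
\[\int\phi\,d\nu=\int_{\Ga'\backslash G}\ \sum_{\ga\in\Ga'}\int_{G^{m-1}}\phi\,\prod_{j=0}^{m-1}f(\tilde x_j^{-1}\tilde x_{j+1})\,d\tilde x_{m-1}\cdots d\tilde x_0,\]
where $\tilde x_m=\ga\tilde x_0$ and the Haar measure on $G$ is fixed.

Suppose that $\phi$ is a product of functions of disjoint arcs of edges. Then $\int\phi\,d\nu$ is the trace of the product of their operators, with a factor $\cT$ for each remaining edge. Under a covering map, integrating upstairs is the same as summing over the closed lifts and integrating downstairs.

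\subsection{Closing up}
\begin{defn}
Let $C_0\ge1$ be a sufficiently large constant depending only on $\bG$. We say that a large $R$ is \emph{$\eps$-adapted} if
\begin{enumerate}
\item $\|\cT_0\|\le\eps$ on every congruence cover;
\item $4(R+2)\,\mu(E_r)\le\eps r$;
\item $C_0Rr^{-1}e^{-(R-1)/4}\le\eps^2$.
\end{enumerate}
\end{defn}

By \eqref{mixing-eq}, conditions (1) and (3) hold for $R=C(\eps)\log(2/r)$. Condition (2) then follows from \eqref{small-eq}, if $c$ is small in terms of $\eps$ and $\bG$.

A \emph{system} is a congruence cover $Y'$ together with at most two $G$-equivariant maps $\pi_i:Y'\to Y$. Given a system and a number $\kappa'\ge0$, put
\[\Phi_j=\prod_ie^{\kappa't_j}w(\pi_iJ_j),\qquad Z_k=\bE\,[\Phi_1\cdots\Phi_k],\qquad Z_m^{\rm cl}=\int\Phi_1\cdots\Phi_m\,d\nu .\]

\begin{prop}\label{closing-prop}
Let $\eps$ be smaller than a suitable absolute constant, and put $\theta=3(8\eps)^{1/15}$. Let $R$ be $\eps$-adapted and let $0\le\kappa'\le\eps/(4R+4)$. For every system there are real numbers $\la,\xi=1+O(\theta)$ such that
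\begin{align}
Z_k&=\xi\la^k+O(\theta^{k/2})&&(k\ge1),\label{open-eq}\\
Z_m^{\rm cl}&=\la^m+O(\theta^{m/2}\deg Y')&&(m\ge7).\label{closed-eq}
\end{align}
The implied constants are absolute, except that the one in \eqref{closed-eq} depends on $\bG$, $\Ga$ and $\eps$.
\end{prop}
\begin{proof}
\emph{Step 1: local terms.} Let $\Phi_j^{(n)}$ be the value of $\Phi_j$ on the chain that keeps the edges $j-n,\dots,j+n$ and has all other steps equal to $a_R$. Put $\phi_{j,0}=1$ and $\phi_{j,1}=\Phi_j^{(1)}-1$, and put $\phi_{j,n}=\Phi_j^{(n)}-\Phi_j^{(n-1)}$ for $n\ge2$. By Lemma~\ref{holder-lem}, \eqref{local-eq} and condition (3),
\[\Phi_j=\sum_{n\ge0}\phi_{j,n},\qquad|\phi_{j,n}|\le\eps^n\quad(n\ge2).\]

Let $A$ be the event that one of the segments used in $\Phi_j^{(1)}$ enters $E_{r/2}$. Then $|\phi_{j,1}|\le1$, and $|\phi_{j,1}|\le\eps$ outside $A$. An orbit that enters $E_{r/2}$ stays in $E_r$ for a further time $r/2$. So $A$ has probability at most $\eps$, by condition (2).

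For $n\ge1$ we regard $\phi_{j,n}$ as a function of the \emph{window} $[j-n-1,j+n+1]$. This window has at most $5n$ edges, and $\phi_{j,n}$ does not depend on the two outer ones. The operator of $1_A$ on the window is therefore $\cT\sfO(1_A)\cT$, where $\sfO(1_A)$ is taken on the three inner edges. It differs from $\Pi\sfO(1_A)\Pi$ by at most $2\eps$ in norm, so its norm is at most $3\eps$. Hence, for all $n\ge1$,
\begin{equation}\label{window-eq}
\|\phi_{j,n}\|_\infty\le2^{1-n},\qquad\|\sfO(|\phi_{j,n}|)\|\le(4\eps)^n\le2^{1-n}(8\eps)^n .
\end{equation}

\emph{Step 2: configurations.} Expand the product of the $\Phi_j$ as a sum over sequences $(n_j)$. Each term is expressed by a product of operators, in which an edge lying in no window contributes $\cT$. For the edges $1,\dots,k$, or for all edges in the closed case, split this $\cT$ as $\Pi+\cT_0$. We call the resulting terms \emph{configurations}, and we call an edge carrying $\Pi$ a \emph{cut}. A configuration without cuts is determined by $(n_j)$.

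Consider a stretch of $l$ edges without cuts. Choose a minimal family of its windows with the same union. Each member meets at most two others. So there is a subfamily of pairwise disjoint windows covering at least a third of the union. This holds on a line and on a circle.

On each run of covered edges, take absolute values and replace the factors outside this subfamily by their sup norms. Apply \eqref{window-eq} to the subfamily, and use $\|\cT_0\|\le\eps$ on the uncovered edges. We find that the operator of the stretch has norm at most
\begin{equation}\label{stretch-eq}
(8\eps)^{l/15}\prod_{n_j\ge1}2^{1-n_j}.
\end{equation}
This remains true if some windows extend beyond the stretch. The sum of \eqref{stretch-eq} over the $l$ indices $n_j$ is $\theta^l$.

Since $\Pi$ has rank one, a configuration factors at its cuts. Let $\beta_l$ be the total contribution between two consecutive cuts at distance $l$. Then $\beta_1=1$ and $|\beta_l|\le\theta^{l-1}$. Put $\beta(z)=\sum_{l\ge1}\beta_lz^l$. On the circle $|z|=\theta^{-1/2}$ we have $|\beta(z)-z|\le2$. By Rouch\'e's theorem, $1-\beta$ has exactly one zero inside this circle. We call it $1/\la$. It is simple and real, and it equals $1+O(\theta)$.

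\emph{Step 3: open chains.} Sort the configurations of $Z_k$ by their first and last cuts. If $l$ of the edges $1,\dots,k$ precede the first cut, they contribute a number $u_l$ that does not depend on $k$. We have $u_0=1$ and $|u_l|\le\theta^l$. Define $u'_l$ in the same way at the other end, and let $u(z),u'(z)$ be the generating series. The configurations without cuts contribute $O(\theta^k)$. Thus
\[Z_k=[z^{k-1}]\,\frac{u(z)u'(z)}{1-\beta(z)}+O(\theta^k).\]
Moving the contour to $|z|=\theta^{-1/2}$ gives \eqref{open-eq}.

\emph{Step 4: closed chains.} Sort the configurations with a cut according to the gap that contains a fixed edge. Their total is
\[[z^m]\,\frac{z\beta'(z)}{1-\beta(z)}=\la^m+O(\theta^{m/2}).\]
We claim that a configuration without cuts is bounded by $O(\deg Y')$ times \eqref{stretch-eq} with $l=m$. There are three cases.

If some edge carries $\cT_0$, we use the trace norm \eqref{tracenorm-eq} for this factor and operator norms for the others.

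If some window has at least $m$ edges, its index satisfies $n\ge\max(2,m/5)$. We use $|\phi_{j,n}|\le\eps^n$, sup norms for the other factors, and $\int d\nu\le\|\cT\|_1$.

Otherwise the windows are proper arcs that cover the circle. We take absolute values and pass to a disjoint subfamily as in Step 2. The result is the trace of a product of operators. We use the trace norm for the factor $\cT$ at one end of one selected window.

In each case we lose at most one factor $\eps$ against \eqref{stretch-eq}. This proves the claim, and summing over $(n_j)$ gives \eqref{closed-eq}.
\end{proof}

\subsection{The escape rate}
Put $L_k=t_1+\dots+t_k$.

\begin{lem}\label{kappa-lem}
For every $\eps>0$ there is $c>0$, depending only on $\eps$ and $\bG$, with the following property. If \eqref{small-eq} holds, there is an $\eps$-adapted $R$ with $\kappa\le\eps/(4R+4)$.
\end{lem}
\begin{proof}
Let $\eps'\le\eps$, and take $c$ so small that an $\eps'$-adapted $R$ exists. Apply Proposition~\ref{closing-prop} with the parameter $\eps'$, the system $(Y,\mathrm{id})$ and $\kappa'=0$. Here $Z_k=\bE\,s(L_k)\le s(k(R-1))$. Hence $e^{-\kappa(R-1)}\ge\la=1+O(\eps'^{1/15})$. It suffices to take $\eps'$ small in terms of $\eps$.
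\end{proof}

\begin{lem}\label{growth-lem}
Suppose $\kappa<\infty$. For $i=1,2$ put $Z_k^{(i)}=\bE\big[(e^{\kappa L_k}s(L_k))^i\big]$. Then $\limsup_k(Z_k^{(i)})^{1/k}=1$.
\end{lem}
\begin{proof}
The bound $e^{\kappa t}s(t)\le e^{o(t)}$ shows that the limit superior is at most $1$. Since $s$ is monotone, there are $y\to\infty$ such that $e^{\kappa t}s(t)\ge e^{-o(y)}$ throughout $[y-R-1,y]$. The sequence $L_k$ always visits this interval, at an index $k\asymp y$. Some such index is a time of visit with probability $\gg1/y$. For this index, $Z_k^{(i)}\ge e^{-o(k)}$.
\end{proof}

\section{Averages over rational conjugacy classes}\label{average-section}

In this section $R$ is as in Lemma~\ref{kappa-lem}, and $\kappa'=\kappa$. For a closed chain in $Y$ with holonomy $\ga$, put
\[\Phi=e^{\kappa\ell(\ga)}w(\ga).\]
Then $0\le\Phi\le2^{m/2}$.

\subsection{The second moment}
For $p$ as in \S\ref{hecke-subsection} and a closed chain $\mathbf x$ in $Y$, put
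\[F_p(\mathbf x)=\sum_{\mathbf x'}\Phi(\pi_p\mathbf x'),\qquad F_p^0(\mathbf x)=\sum_{\mathbf x'}1,\]
where $\mathbf x'$ runs over the lifts of $\mathbf x$ to $Y_p$ that are closed of period $m$. Let $\bar F$ and $\bar F^0$ be the averages of these functions over the primes $p\in[N,2N]$ at which $\bG$ splits. By the Chebotarev theorem there are $\gg N/\log N$ such primes.

\begin{prop}\label{variance-prop}
For every $B_1>0$ there are $B$ and $\eps$, depending only on $B_1$ and $\bG$, such that for $N=e^{Bm}$ and $m\to\infty$,
\[\int(\bar F-1)^2d\nu+\int(\bar F^0-1)^2d\nu\ll e^{-2B_1m}.\]
\end{prop}
\begin{proof}
It is enough to treat $\bar F$, since $\bar F^0$ is the case $E=\varnothing$. All the covers below have degree at most $N^C$. Put
\[\Delta=N^C\theta^{m/2}+4^mN^{-2/b}+2^mN^{-1}\log N .\]
Choose first $B$ large and then $\eps$ small, so that $\Delta\ll e^{-2B_1m}$.

For a system with no maps, $Z_k=1$ and so $\la=1$. By \eqref{closed-eq}, the measure $\nu$ has total mass $1+O(\Delta)$ on each of these covers.

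For the system $(Y_p,\pi_p)$ we have $Z_k=Z_k^{(1)}$. So $\la=1$ by Lemma~\ref{growth-lem}, and
\[\int F_p\,d\nu=Z_m^{\rm cl}=1+O(\Delta).\]

For $p\ne q$, the integral $\int F_pF_q\,d\nu$ is $Z_m^{\rm cl}$ for the system $(Y_{pq},\pi_p,\pi_q)$. Let $Z_k^{pq}$, $\xi_{pq}$ and $\la_{pq}$ be the quantities attached to this system. Fix the steps of a random chain in $Y$. Then $e^{\kappa L_k}w(J_1)\cdots w(J_k)$ is a function of $x_0\in Y$. It is bounded by $2^{k/2}$ and has mean $e^{\kappa L_k}s(L_k)$. Applying \eqref{hecke-eq} to it and averaging over the steps, we get
\begin{equation}\label{independence-eq}
Z_k^{pq}=Z_k^{(2)}+O\big(2^k(pq)^{-1/b}\big).
\end{equation}

Let $p,q\to\infty$ along a sequence on which $\xi_{pq}$ and $\la_{pq}$ converge, say to $\xi_2$ and $\la_2$. By \eqref{open-eq} and \eqref{independence-eq}, we have $Z_k^{(2)}=\xi_2\la_2^k+O(\theta^{k/2})$. Lemma~\ref{growth-lem} forces $\la_2=1$.

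Now return to $p,q\in[N,2N]$. Using \eqref{open-eq} and \eqref{independence-eq} with $k=m$ and $k=2m$, we find
\[\xi_{pq}\la_{pq}^m=\xi_2+O(\Delta),\qquad\xi_{pq}\la_{pq}^{2m}=\xi_2+O(\Delta).\]
Dividing gives $\la_{pq}^m=1+O(\Delta)$. By \eqref{closed-eq},
\[\int F_pF_q\,d\nu=1+O(\Delta).\]

Finally, $\int F_p^2\,d\nu\le2^m\int(F_p^0)^2d\nu$. The last integral is the mass of the closed chains in $Y_p\times_YY_p$, which is $O(1)$ by Lemma~\ref{components-lem}. Expanding the square, we obtain $\int(\bar F-1)^2d\nu\ll\Delta$.
\end{proof}

\subsection{From chains to geodesics}
\begin{lem}\label{mass-lem}
The closed chains in $Y$ with holonomy conjugate to $\ga$ have mass $\ell_0(\ga)\,I_m(\ga)$, where $I_m(\ga)$ depends only on the conjugacy class of $\ga$ in $G$. There is $c_1>0$, depending only on $\bG$, such that for large $m$
\[I_m(\ga)\gg m^{-1}c_1^m\,e^{-hmR}\qquad\text{whenever }mR\le\ell(\ga)\le(m+1)R .\]
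\end{lem}
\begin{proof}
The mass is $\int_{\Ga_\ga\backslash G}f^{*m}(x^{-1}\ga x)\,dx$. This is $\vol(\Ga_\ga\backslash G_\ga)$ times an orbital integral. The centralizer $G_\ga$ is the product of $\bR$ and a compact group, so the volume is proportional to $\ell_0(\ga)$.

Choose a symmetric, $M_0$-bi-invariant neighbourhood $U_1$ of $M_0$ such that $\psi\ge1/C$ on $U_1^3$. On $U_1a_RU_1^2$ we then have
\[f\ge C^{-1}\vol(U_1\cap a_RU_1a_{-R})\ge C^{-1}e^{-hR}.\]
Let $\ell=\ell(\ga)$ and choose $g$ with $g^{-1}\ga g\in a_\ell M_0$. For large $m$ we have $a_{\ell/m-R}\in U_1$. Take any $\tilde x_j\in ga_{j\ell/m}U_1$ for $0\le j<m$, and put $\tilde x_m=\ga\tilde x_0$. Then all $m$ steps lie in $U_1a_RU_1^2$. The image of $gU_1$ in $\Ga_\ga\backslash G$ has volume $\gg1$, because its image in $Y$ does. So the mass is $\gg(C^{-1}\vol(U_1)\,e^{-hR})^m$. We conclude with $\ell_0(\ga)\ll m$.
\end{proof}

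For $\sigma\in\fC(\bQ)$ define the weighted multiplicities
\[n(\sigma)=\sum_{\chi(\ga)=\sigma}\ell_0(\ga),\qquad n_E(\sigma)=\sum_{\chi(\ga)=\sigma}\ell_0(\ga)\,w(\ga),\]
where $\ga$ runs over closed geodesics. Only geodesics disjoint from $E$ contribute to $n_E$. We define $n(\fo)$ and $n_E(\fo)$ in the same way for a conjugacy class $\fo$ of $\bG(\bQ)$.

\begin{thm}\label{average-thm}
There is $c>0$, depending only on $\bG$, such that \eqref{small-eq} implies, for some $\eta_1>0$,
\[\sum_{\ell(\sigma)\le L}\big|e^{\kappa\ell(\sigma)}n_E(\sigma)-n(\sigma)\big|\ll e^{(h-\eta_1)L}.\]
\end{thm}
\begin{proof}
Choose $B_1$ with $2e^{-B_1}\le e^{-2}c_1$. Take $\eps$ from Proposition~\ref{variance-prop}, and then take $c$ and $R$ from Lemma~\ref{kappa-lem}.

Let $\int_\fo$ denote the integral over the closed chains with holonomy in $\fo$. Both maps $Y_p\to Y$ preserve the $\bG(\bQ)$-conjugacy class of the holonomy, and they are isomorphic as covers. We integrate $\Phi\circ\pi_p$ over the closed chains in $Y_p$ with holonomy in $\fo$, and push forward along each map. This gives
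\[\int_\fo F_p\,d\nu=\int_\fo\Phi\,F_p^0\,d\nu .\]
Therefore
\[\int_\fo(\Phi-1)\,d\nu=\int_\fo(\bar F-1)\,d\nu-\int_\fo\Phi\,(\bar F^0-1)\,d\nu .\]
By Proposition~\ref{variance-prop} and the Cauchy--Schwarz inequality, the sum over $\fo$ of the absolute values is $O(2^me^{-B_1m})$.

By Lemma~\ref{mass-lem}, the left side equals $I_m(\fo)\big(e^{\kappa\ell(\fo)}n_E(\fo)-n(\fo)\big)$. Hence
\[\sum_{mR\le\ell(\fo)\le(m+1)R}\big|e^{\kappa\ell(\fo)}n_E(\fo)-n(\fo)\big|\ll m\,e^{hmR-2m}.\]
Summing over $m$ and grouping the classes by $\chi(\fo)$ gives the theorem with $\eta_1=1/R$.
\end{proof}

\section{Admissible characteristic polynomials}\label{arith-section}

Theorem~\ref{average-thm} is informative for those $\sigma$ with $n(\sigma)$ of size about $e^{h\ell(\sigma)/2}$. We now show that almost every admissible $\sigma$ has such a multiplicity.

\subsection{Counting in the Steinberg base}
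\begin{lem}\label{box-lem}
There is $\varsigma>0$ with the following property. For large $L$, in a suitable basis of $\fC(\bZ)$, the set
\[\mathcal R_L=\bigcup_{0<\ell\le L}\chi(a_\ell M_0)\]
lies in a box $\cB_L$ of volume $O(e^{hL/2})$ whose sides are all at least $e^{\varsigma L}$. Moreover $\vol\mathcal R_L\gg e^{hL/2}$ and $\sup_{\cB_L}|D|\gg e^{hL}$.
\end{lem}
\begin{proof}
On $\mathcal R_L$ we have $|\chi_i|\le Ce^{L\varpi_i(H)}$, and the product of these bounds is $O(e^{hL/2})$. The field factors of $F$ correspond to the Galois orbits of indices $i$. Since $\bG$ is almost $\bQ$-simple, each orbit meets a simple factor in which $H$ has a nonzero component. So each orbit contains an index with $\varpi_i(H)>0$. By Dirichlet's theorem, multiplication by a unit of $\cO_F$ makes the bounds within each orbit comparable to one another. This gives the box.

Consider a Cartan subgroup $\{a_t\}\times T_0$ with $T_0\subset M_0$. On it, $\chi$ is at most $|W|$ to one, and its Jacobian is proportional to $|D|^{1/2}$. For $x$ in a fixed open subset of $T_0$ and $\ell\ge1$, we have $|D(a_\ell x)|\asymp e^{h\ell}$. The last two assertions follow.
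\end{proof}

We shall use Davenport's lemma \cite{Da51}. In our situation it says that a semialgebraic subset of $\cB_L$ of bounded complexity contains the expected number of points of any fixed congruence class, up to an error $O(e^{(h/2-\varsigma)L})$.

\subsubsection{Typical points}
Only finitely many classes in $H^1(\bQ,X^*(Z))$ are unramified outside $S$. Fix a finite Galois extension $k/\bQ$ that splits $\bG$ and kills all these classes. We call $\sigma$ \emph{generic} if $D(\sigma)\ne0$ and $\mathrm{Gal}(\bar\bQ/k)$ acts on $X^*(T_\sigma)$ through all of $W$. Given $L$ and $0<\delta<\varsigma$, we call $\sigma\in\fC(\bZ)\cap\cB_L$ \emph{$\delta$-typical} if it is generic and
\[|D(\sigma)|\ge e^{(h-\delta)L},\qquad|D(\sigma)|_p\ge e^{-\delta L}\quad(p\in S).\]

\begin{lem}\label{typical-lem}
For some $\eta_2>0$ depending on $\delta$, all but $O(e^{(h/2-\eta_2)L})$ points of $\fC(\bZ)\cap\cB_L$ are $\delta$-typical.
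\end{lem}
\begin{proof}
By the Remez inequality in several variables \cite{BG73}, the condition on $|D|$ fails on an exponentially small proportion of the volume of $\cB_L$. Davenport's lemma transfers this bound to lattice points.

For $p\in S$, the density of the residues modulo $p^j$ at which the nonzero polynomial $D$ vanishes decays exponentially in $j$. Take $p^j\asymp e^{\delta L}$, which is smaller than every side of the box. This handles the conditions at $S$.

Finally, fix a conjugacy class in $W$, and let $p$ be a large prime that splits completely in $k$. Counting regular points in the corresponding torus over $\bF_p$ shows that a proportion at least $1/(2|W|)$ of $\fC(\bF_p)$ has $D\ne0$ and Frobenius in the given class. For distinct primes up to $e^{\varsigma L/4}$, these events are pairwise independent on $\cB_L$ up to an error $O(e^{-\varsigma L/2})$. By Chebyshev's inequality, none of them occurs for only a proportion $O(Le^{-\varsigma L/4})$ of the points. A subgroup of $W$ that meets every conjugacy class is all of $W$. The lemma follows.
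\end{proof}

\begin{lem}\label{length-lem}
The number of generic admissible $\sigma$ with a given value of $\ell(\sigma)$ is bounded.
\end{lem}
\begin{proof}
Let $\rho_H\in\sfP$ be the sum of the roots that are positive on $H$. The point $\sigma$ is represented by an element $x\in T_\sigma(\bQ)$ with $\rho_H(x)=\pm e^{h\ell(\sigma)}$. The Galois group acts on $\sfP$ through a group of bounded order, which contains $W$ and permutes the simple factors transitively. So the orbit of $\rho_H$ spans a sublattice of bounded finite index. The values of this orbit at $x$ are algebraic conjugates of $\pm e^{h\ell(\sigma)}$. Hence $\ell(\sigma)$ determines the eigenvalues of $x$, and therefore $\sigma$, up to boundedly many choices.
\end{proof}

\subsection{Multiplicities}
Let $\sigma\in\fC(\bZ)$ with $D(\sigma)\ne0$, and write $T=T_\sigma$. The form $\omega_\sigma=\omega_\bG/\chi^*\omega_\fC$ is an invariant gauge form on $X_\sigma$. Define a gauge form on $T$ by $\omega_\bG=\omega_T\,\omega_\sigma$. By \S\ref{base-subsection} and the Weyl integration formula,
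\begin{equation}\label{forms-eq}
\omega_T=\pm c_2\,D(\sigma)^{-1/2}\,\omega^{\rm can},
\end{equation}
where $c_2\in\bar\bQ^\times$ does not depend on $\sigma$. Let $L(\cdot,T)$ be the Artin $L$-function of $X^*(T)$. For $x\in X_\sigma(\bQ_p)$, let $v_p(x)$ be the $\omega_\sigma$-volume of the set of $\bG(\bQ_p)$-conjugates of $x$ that lie in $K_p$.

\begin{lem}\label{regular-lem}
For $p\notin S$ there is $\ga_p\in K_p\cap X_\sigma(\bQ_p)$ with $v_p(\ga_p)\ge1/C$. If $p\nmid D(\sigma)$, then $v_p(\ga_p)=\vol(K_p)\,L_p(1,T)$.
\end{lem}
\begin{proof}
By Lang's theorem, the regular class over the reduction of $\sigma$ has an $\bF_p$-point. Its centralizer has dimension $d$ and boundedly many components. So the class has at least $p^{\dim\bG-d}/C$ rational points. The map $\chi$ is smooth at these points, and Hensel's lemma gives $\vol X_\sigma(\bZ_p)\ge1/C$. The group $\bG(\bQ_p)$ has at most $|H^1(\bQ_p,T)|\le C$ orbits on $X_\sigma(\bQ_p)$. We take the orbit whose intersection with $K_p$ has the largest volume.

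If $p\nmid D(\sigma)$, then $X_\sigma$ is a smooth homogeneous space over $\bZ_p$ whose stabilizer is a torus. So $X_\sigma(\bZ_p)$ is a single $K_p$-orbit, and its volume is $\vol(K_p)\,p^d/|T(\bF_p)|$.
\end{proof}

We want to realize these large local orbits by a single rational element. The next lemma removes the obstruction.

\begin{lem}\label{cohomology-lem}
Let $\sigma$ be generic and let $\zeta\in H^1(\bQ,X^*(T))$. Suppose that for each $p\notin S$, the class $\zeta$ is orthogonal to the image of $H^1(\bZ_p,Z)$ in $H^1(\bQ_p,T)$. Then $\zeta=0$.
\end{lem}
\begin{proof}
Under local duality, the unramified classes of $Z$ and of $X^*(Z)=\sfP/\sfQ$ are exact annihilators of each other. So the image of $\zeta$ in $H^1(\bQ,\sfP/\sfQ)$ is unramified outside $S$, and it vanishes over $k$. Hence $\zeta|_k$ comes from a cocycle $z:W\to\sfQ$.

For a simple reflection $s_i$ we have $s_iz(s_i)=-z(s_i)$. Thus $z(s_i)=n_i\alpha_i$ with $n_i\in\bZ$. It follows that $z(s)=y-sy$ for all $s\in W$, where $y=\sum n_i\varpi_i\in\sfP$. So $\zeta|_k=0$. Restriction to $k$ is injective, because $\sfP^W=0$.
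\end{proof}

\begin{prop}\label{multiplicity-prop}
Let $\sigma$ be admissible and generic. For every $\delta>0$,
\[n(\sigma)\gg|D(\sigma)|^{1/2-\delta}\prod_{p\in S}|D(\sigma)|_p^{1/2}.\]
\end{prop}
\begin{proof}
Choose a loxodromic $\ga_\infty\in G$ and an element $(\ga_p)_{p\in S}\in K_S$ above $\sigma$. For $p\notin S$ choose $\ga_p$ as in Lemma~\ref{regular-lem}.

\emph{A rational element.} We use two facts from global duality for tori \cite[Ch.~I, \S4]{Mil06}, \cite[Ch.~6]{PR94}. First, the locally trivial classes in $H^2(\bQ,T)$ are dual to the locally trivial classes in $H^1(\bQ,X^*(T))$. Second, the sequence
\[H^1(\bQ,T)\to\bigoplus_vH^1(\bQ_v,T)\to H^1(\bQ,X^*(T))^\vee\]
is exact.

The quotient stack $[X_\sigma/\bG]$ is a gerbe banded by $T$. Its objects are the $\bG$-torsors with an equivariant map to $X_\sigma$, and the $\ga_v$ give objects at all places. By the first fact and Lemma~\ref{cohomology-lem}, it has an object $x$ over $\bQ$. The differences $\ga_v-x$ lie in $H^1(\bQ_v,T)$, and almost all of them vanish by Lang's theorem.

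For $p\notin S$ we may conjugate $\ga_p$ by an element of $\bG_{\rm ad}(\bZ_p)$. This preserves $K_p$ and $v_p(\ga_p)$. It changes $\ga_p-x$ by the image of a class in $H^1(\bZ_p,Z)$, and every such class arises. By Lemma~\ref{cohomology-lem}, these images generate the finite group $H^1(\bQ,X^*(T))^\vee$. After finitely many such changes, the family $(\ga_v-x)$ therefore comes from $H^1(\bQ,T)$.

Twisting $x$, we get a global object that is isomorphic to $\ga_v$ at each place. Its underlying torsor is locally trivial. It is therefore trivial, by the Hasse principle for simply connected groups \cite[Ch.~6]{PR94}. We obtain $\ga\in X_\sigma(\bQ)$ that is conjugate to $\ga_v$ at every place $v$.

\emph{The mass formula.} Let $\fo$ be the $\bG(\bQ)$-conjugacy class of $\ga$. The torus $T$ is anisotropic. For the measure $|\omega_T|_\infty\prod_pL_p(1,T)|\omega_T|_p$, the quotient $T(\bQ)\backslash T(\bA)$ has volume $\mathrm{Tam}(T)\,L(1,T)$, where $\mathrm{Tam}(T)$ is the Tamagawa number. Unfold the contribution of $\fo$ to the trace formula, once on $\Ga\backslash G$ and once on $\bG(\bQ)\backslash\bG(\bA)$. By strong approximation this gives
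\[\sum_{\ga'}\vol(\Ga_{\ga'}\backslash G_{\ga'})\asymp\mathrm{Tam}(T)\,L(1,T)\;v_S\prod_{p\notin S}\frac{v_p(\ga_p)}{\vol(K_p)L_p(1,T)} .\]
Here $\ga'$ runs over the $\Ga$-conjugacy classes in $\fo\cap\Ga$, and $v_S$ is the volume of the set of $\bG(\bQ_S)$-conjugates of $\ga$ in $K_S$.

The groups $G_{\ga'}$ are conjugate to a fixed Cartan subgroup. So by \eqref{forms-eq}, the left side is $\asymp|D(\sigma)|^{-1/2}n(\fo)$. We bound the factors on the right in turn.

Ono's formula \cite{On63} gives $\mathrm{Tam}(T)\gg1$. The splitting field of $T$ has bounded degree, and it is unramified outside $S$ and the primes dividing $D(\sigma)$. Artin induction and the Brauer--Siegel theorem therefore give $L(1,T)\gg|D(\sigma)|^{-\delta/2}$.

By Lemma~\ref{regular-lem}, the factor at $p\notin S$ equals $1$ unless $p\mid D(\sigma)$, and it is always at least $1/C$. So the product is $\gg|D(\sigma)|^{-\delta/2}$.

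For $p\in S$ there are only finitely many conjugacy classes of maximal tori in $\bG(\bQ_p)$. So compact subgroups of $T(\bQ_p)$ have bounded volume for $\omega^{\rm can}$. By \eqref{forms-eq}, the $K_S$-orbit of $(\ga_p)_{p\in S}$ has volume $\gg\prod_{p\in S}|D(\sigma)|_p^{1/2}$. This bounds $v_S$ from below.

Since $n(\sigma)\ge n(\fo)$, the proposition follows.
\end{proof}

\subsection{Proof of the main results}
\begin{thm}\label{main-thm}
Let $c$ be as in Theorem~\ref{average-thm}, and suppose that \eqref{small-eq} holds. There is $\eta>0$ such that the following hold as $L\to\infty$.
\begin{enumerate}
\item There are $\asymp e^{hL/2}$ admissible $\sigma$ with $\ell(\sigma)\le L$. All but $O(e^{(h/2-\eta)L})$ of them satisfy
\[n_E(\sigma)=\big(1+O(e^{-\eta L})\big)\,e^{-\kappa\ell(\sigma)}\,n(\sigma)>0 .\]
\item The closed geodesics of $M$ have $\asymp e^{hL/2}$ distinct lengths up to $L$. All but $O(e^{(h/2-\eta)L})$ of them are lengths of closed geodesics disjoint from $E$.
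\end{enumerate}
\end{thm}
\begin{proof}
Lemma~\ref{box-lem} gives the upper bound for both counts. The map $\chi$ is a submersion at regular elements, so $\chi(K_S)$ contains a congruence class. By Lemma~\ref{box-lem} and Davenport's lemma, this class has $\gg e^{hL/2}$ points in $\mathcal R_L$ with $D\ne0$. These points are admissible by Lemma~\ref{regular-lem}.

Let $\eta_1$ be as in Theorem~\ref{average-thm}. By Proposition~\ref{multiplicity-prop}, we can fix $\delta$ so small that every $\delta$-typical admissible $\sigma$ satisfies
\[n(\sigma)\gg e^{(h/2-\eta_1/3)L}.\]
By Theorem~\ref{average-thm}, the inequality
\[\big|e^{\kappa\ell(\sigma)}n_E(\sigma)-n(\sigma)\big|>e^{-\eta_1L/3}\,n(\sigma)\]
holds for only $O(e^{(h/2-\eta_1/3)L})$ such $\sigma$ with $\ell(\sigma)\le L$. Together with Lemma~\ref{typical-lem}, this proves (1) with $\eta=\min(\eta_1/3,\eta_2)$.

There are $\gg e^{hL/2}$ typical admissible points with $\ell(\sigma)\le L$, and each of them comes from a closed geodesic. By Lemma~\ref{length-lem} they give $\gg e^{hL/2}$ distinct lengths. A length of $M$ that is not attained away from $E$ equals $\ell(\sigma)$ for an admissible $\sigma$ with $n_E(\sigma)=0$. So (2) follows from (1).
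\end{proof}

\begin{proof}[Proof of the Corollary]
Let $E$ be the set of unit vectors based on $\Sigma$, and take $r=1$. The $1$-neighbourhood of $\Sigma$ has volume at most $C\,\mathrm{area}(\Sigma)$. So \eqref{small-eq} holds when $c'$ is small. A closed geodesic disjoint from $\Sigma$ is conjugate into $\Lambda$, and Theorem~\ref{main-thm} applies. Finally, $\Lambda$ has infinite index, because it lies in the kernel of the nonzero homomorphism $\Ga\to\bZ$ given by intersection with $\Sigma$.
\end{proof}

\end{document}
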